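\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Risk}{\mathsf{Risk}}
\newcommand{\Conn}{\mathsf{Conn}}
\newcommand{\Path}{\mathsf{Path}}
\DeclareMathOperator{\Var}{Var}

\title{Detecting connected clusters in the plane:\\ Universal minimax thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
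\maketitle

\begin{abstract}
An unknown connected set of $k$ sites, of arbitrary shape, is hidden in an $n\times n$ grid of independent noise. How weak can the signal on these sites be before the set becomes undetectable? We answer this question up to absolute constants for every $k$. For a Gaussian mean shift $\mu$, the threshold is
\[
\mu^2\asymp\min\Big\{\frac{n^2}{k^2},\ \frac{\log n}{k}+\frac{1}{\log(2+k/\log n)}\Big\}.
\]
It is attained in polynomial time, and self-avoiding paths are already as hard to detect as general clusters. In particular, the threshold for an undirected path crossing the grid is $\mu\asymp(\log n)^{-1/2}$. This closes, for such paths, the gap between the lower bound $(\log n)^{-1}(\log\log n)^{-1/2}$ of Arias-Castro, Cand\`es, Helgason, and Zeitouni (2008) and the upper bound of Chatterjee and Zeitouni (2018). Our lower bound is a second moment calculation, which can be written in terms of the Efron--Stein decomposition of the likelihood ratio that Kunisky (2024) used to study low coordinate degree algorithms. We control its components of all degrees for a new random curve, whose direction turns by square-summable angles across scales. For weak signals the thresholds depend on the noise only through its Fisher information.
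\end{abstract}

\tableofcontents

\section{Introduction}

A contaminant in a river system, a crack in an image, and an outbreak in a sensor network each affect a set of locations about which little is known except that it is connected. When the effect on each location is far below the noise level, connectivity is the only structure that a test can use. It is therefore a basic question in spatial statistics how much connectivity is worth. In the plane the answer has been missing, because the most difficult clusters are thin and are critical at every length scale at once.

\subsection{Detecting connected clusters}

\begin{definition}[Cluster model]
Let $\sP_0,\sP_1$ be probability measures on a common space, which may depend on $n$. For $S\subseteq[n]^2$, let $\PP_S$ be the law of independent observations $(y_v)_{v\in[n]^2}$ with $y_v\sim\sP_1$ for $v\in S$ and $y_v\sim\sP_0$ otherwise. Write $\QQ=\PP_\varnothing$. The \emph{minimax risk} of a family $\mathcal S$ of subsets of $[n]^2$ is
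\[
\Risk(\mathcal S)=\inf_{\mathsf{test}}\Big\{\QQ[\mathsf{test}=1]+\max_{S\in\mathcal S}\PP_S[\mathsf{test}=0]\Big\}.
\]
\end{definition}

\noindent Risk tending to zero means reliable detection, and risk tending to one means that no test improves on guessing. The \emph{Gaussian model} has $\sP_0=\mathcal N(0,1)$ and $\sP_1=\mathcal N(\mu,1)$.

\begin{definition}[Clusters and paths]
$\Conn_k$ is the family of nearest-neighbor connected subsets of $[n]^2$ with at least $k$ sites. $\Path_k\subseteq\Conn_k$ is the family of vertex sets of self-avoiding paths with $k$ sites.
\end{definition}

Two elementary tests cover the extremes. Scanning over all clusters is optimal for $k=o(\log n)$, as shown by Arias-Castro, Cand\`es, and Durand \cite{ACD11}. Summing all the observations succeeds when $\mu k/n\to\infty$. The question is what happens in between. The most studied case is a path crossing the grid. There the results of \cite{ACHZ08,CZ18} show that detection is possible when $\mu\gg(\log n)^{-1/2}$ and impossible when $\mu\ll(\log n)^{-1}(\log\log n)^{-1/2}$.

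\subsection{Coordinate decomposition}

Kunisky \cite{Kun24} analyzes a mixture of product measures by splitting its likelihood ratio according to the set $T$ of coordinates on which each piece depends. The pieces are orthogonal. In our setting, with $S$ drawn from a prior, the piece indexed by $T$ has squared norm
\[
R^{|T|}\,\Pr[T\subseteq S]^2,\qquad R=\chi^2(\sP_1\,\|\,\sP_0).
\]
The noise thus enters through one number, and the rest is a geometric question about the prior.

In \cite{Kun24} this expansion is truncated at low degree in order to bound the power of efficient algorithms. We instead bound every degree, which amounts to the standard second moment method and gives an information-theoretic result. In the other direction, our test is assembled from functions of low coordinate degree in the sense of \cite{Hop18,Kun24}.

\subsection{Summary of contributions}

\paragraph{The threshold}
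Our main result covers all cluster sizes.

\begin{theorem}[Informal]
In the Gaussian model, $\Conn_k$ and $\Path_k$ have the same detection threshold up to absolute constants, and a polynomial-time test attains it:
\begin{center}
\begin{tabular}{lccc}
\toprule
size & $k\le 2\log n$ & $2\log n\le k\le n\sqrt{\log n}$ & $k\ge n\sqrt{\log n}$\\
\midrule
critical $\mu^2$ & $(\log n)/k$ & $1/\log(k/\log n)$ & $n^2/k^2$\\
\bottomrule
\end{tabular}
\end{center}
For weak signals in other regular noise models, $\mu^2$ is multiplied by the Fisher information.
\end{theorem}

\paragraph{An unpredictable curve}
The main step is to construct a random curve of length about $w=2^K$ such that the overlap of two independent copies has exponential moments at rate $1/K$. Here is the intuition. Two curves overlap heavily when they run parallel. Suppose that, given the direction of the curve at one scale, its direction $d$ dyadic scales lower is uncertain by an angle $\omega(d)$. We will see that the rate is then the reciprocal of $\sum_{d\le K}1/\omega(d)$.

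The prior in \cite{ACHZ08} perturbs the slope by about $1/K$ at each scale, so that the perturbations are summable. That analysis gives the value $K^2$ for this sum. However, wiggling a curve by an angle $a$ changes its length only by a factor $1+O(a^2)$. A curve that is free to turn around therefore needs only \emph{square}-summable perturbations. We use this freedom to obtain $\omega(d)\gtrsim(d/K)^{3/4}$ for all but the smallest $d$, which makes the sum $O(K)$.

\subsection{Related work}

\paragraph{Cluster detection}
The general problem is studied in \cite{ABDL10,ACD11}, and the reduction of lower bounds to exponential moments of overlaps is standard in that literature. Tests for connected clusters based on percolation and on convex relaxation appear in \cite{AG13,QS14}. To our knowledge, matching bounds for arbitrary planar clusters were not known for any $k$ with $\log n\ll k\le n$.

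\paragraph{Trails of evidence}
The closest works are \cite{ACHZ08}, which treats directed paths with a known starting point, and \cite{CZ18}, which extends the upper bound to an unknown starting point and to undirected paths. The idea of repeatedly applying a multiscale quadratic statistic is due to Chatterjee and Zeitouni \cite{CZ18}, who build on Lacoin \cite{Lac10}. We give a self-contained version that tolerates arbitrary clusters and general noise. We combine it with a percolation argument to obtain the correct dependence on $k$. Berger and Peres \cite{BP13} study a related problem for random walk trails.

\paragraph{Unpredictable paths}
Random paths with exponential intersection tails were introduced by Benjamini, Pemantle, and Peres \cite{BPP98}. H\"aggstr\"om and Mossel \cite{HM98} gave the construction by summable perturbations, and Hoffman \cite{Hof98} showed that its predictability profile is optimal. We use their construction as a small smoothing term. The principle that square-summable angles preserve length is classical in geometric measure theory \cite{Jon90,DT99}.

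\paragraph{Efron--Stein decomposition}
The decomposition goes back to Hoeffding and to \cite{ES81}. For partition functions of directed polymers it is known as the polynomial chaos expansion; see \cite{AKQ14}.

\section{Notation}

We write $[n]=\{1,\dots,n\}$, $\log$ for the base-two logarithm, and $\ln$ for the natural one. The letters $c,C$ denote positive absolute constants that may change from line to line. Limits are taken as $n\to\infty$, with $1\le k=k(n)\le n^2$ arbitrary. We identify $\mathbb R^2$ with $\CC$ and write $\e(\theta)=\exp(\sqrt{-1}\,\theta)$.

The \emph{trace} of a continuous curve is the set of sites $v\in\ZZ^2$ such that the closed unit square centered at $v$ meets the curve. A trace is nearest-neighbor connected, and curves that intersect have traces that intersect.

\section{Main results}

\subsection{General theory}

\begin{definition}[Signal strength and critical rate]
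We define
\[
D_+=\ln\big(1+\chi^2(\sP_1\,\|\,\sP_0)\big),\qquad D_-=-2\ln\int\sqrt{d\sP_0\,d\sP_1},
\]
\[
\tau=\tau(n,k)=\frac{\log n}{k}+\frac{1}{\log(2+k/\log n)}.
\]
\end{definition}

\noindent The first two quantities are the R\'enyi divergences of orders $2$ and $1/2$. In the Gaussian model, $D_+=\mu^2$ and $D_-=\mu^2/4$.

\begin{theorem}[Lower bound]\label{thm:lower}
There is an absolute constant $c_*>0$ such that, if $D_+\le c_*\tau$ and $D_+k^2/n^2\to0$, then $\Risk(\Path_k)\to1$.
\end{theorem}

\begin{theorem}[Upper bound]\label{thm:upper}
There is an absolute constant $C_*$ such that, if $D_-\ge C_*\tau$ or $D_-k^2/n^2\to\infty$, then $\Risk(\Conn_k)\to0$. This is achieved by a test using $n^{O(1)}$ arithmetic operations on the single-site likelihood ratios.
\end{theorem}

The lower bound rests on the following result, which involves no statistics.

\begin{theorem}[Intersection tails in the plane]\label{thm:curve}
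There are absolute constants $w_0,c_1,C_1>0$ such that, for every power of two $w\ge w_0$, there is a random continuous curve $f:[0,w]\to\CC$ with the following properties.
\begin{enumerate}
\item Always, $|f(t)-t|\le w/100$ for all $t$.
\item Let $\Sigma,\Sigma'$ be the traces of two independent copies of $f$, each moved by an arbitrary fixed isometry of the plane. Then
\[
\EE\exp\big(\lambda|\Sigma\cap\Sigma'|\big)\le1+C_1\lambda\qquad\text{for all }0\le\lambda\le c_1/\log w.
\]
\end{enumerate}
\end{theorem}

\subsection{Applications}

\begin{corollary}[Gaussian clusters]\label{cor:gauss}
In the Gaussian model, let $\mu_*^2=\min\{\tau,n^2/k^2\}$. The risks of $\Path_k$ and $\Conn_k$ both tend to one if $\mu/\mu_*\to0$, and both tend to zero if $\mu/\mu_*\to\infty$. When $k=o(n\sqrt{\log n})$, the conditions $\mu\le c\mu_*$ and $\mu\ge C\mu_*$, respectively, suffice.
\end{corollary}

\begin{corollary}[Undirected crossings]\label{cor:cross}
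In the Gaussian model, the risk of the family of self-avoiding paths joining the left and right sides of $[n]^2$ tends to one if $\mu\le c/\sqrt{\log n}$, and tends to zero if $\mu\ge C/\sqrt{\log n}$.
\end{corollary}

\noindent Thus the rate obtained in \cite{CZ18} is optimal for undirected paths.

\begin{corollary}[Channel universality]\label{cor:univ}
Let $(\mathcal Q_x)$ be a fixed family of laws with $d\mathcal Q_x/d\mathcal Q_0=1+x\,\sigma+o(x)$ in $L^2(\mathcal Q_0)$ as $x\to0$, and suppose that the Fisher information $F=\EE_{\mathcal Q_0}\sigma^2$ is positive. Let $\sP_0=\mathcal Q_0$ and $\sP_1=\mathcal Q_{x_n}$ with $x_n\to0$. Then Corollaries~\ref{cor:gauss} and~\ref{cor:cross} hold with $\sqrt F\,|x_n|$ in place of $\mu$, with constants that do not depend on the family.
\end{corollary}

\noindent For example, keeping only the signs of Gaussian observations gives $F=2/\pi$, and erasing each observation with a fixed probability $p$ gives $F=1-p$, as computed in \cite{Kun24}.

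\begin{remark}[Scope]
We do not determine the optimal constants. The curve of Theorem~\ref{thm:curve} may point in any direction at small scales, so our lower bound makes no claim about the smaller family of directed paths.
\end{remark}

\section{An unpredictable curve}

Throughout this section $w=2^K$, the integer $K$ is sufficiently large, and $\eta=1/K$. The constant $\eps>0$ is small and absolute, and is fixed after Lemma~\ref{lem:flat}.

\subsection{Construction}

For a \emph{level} $j\in[K]$, let $2^{\nu(j)}$ be the largest power of two dividing $j$, and set
\[
a_j=\eps\,\big(2^{\nu(j)}/K\big)^{3/4}.
\]

\begin{proposition}[Amplitudes]\label{prop:amp}
The following hold.
\begin{enumerate}
\item $a_j\le\eps$ and $\sum_ja_j^2\le4\eps^2$.
\item Any $q$ consecutive levels include one with $a_j\ge\eps(q/2K)^{3/4}$.
\item The sum of $a_j$ over any $q$ consecutive levels is at most $\eps+\eps q(q/K)^{3/4}$.
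\end{enumerate}
\end{proposition}
\begin{proof}
At most $K2^{-\nu}$ levels have $\nu(j)=\nu$. Hence $\sum_ja_j^2\le\eps^2K^{-1/2}\sum_{2^\nu\le K}2^{\nu/2}\le4\eps^2$. Among $q$ consecutive integers, at least one has $2^{\nu(j)}>q/2$, and at most one has $2^{\nu(j)}\ge q$.
\end{proof}

Let $\psi$ be the odd function with $\psi(u)=u$ on $[0,1]$, $\psi(u)=2-u$ on $[1,2]$, and $\psi(u)=0$ for $u\ge2$. It is $1$-Lipschitz, and $\psi\ge1/2$ on $[1/2,3/2]$. It has a primitive that is supported on $[-2,2]$ and bounded by $1$. Take the following independent random variables:
\begin{itemize}
\item $\xi_{j,z}$ uniform on $[-a_j,a_j]$, for $j\in[K]$ and $z\in\ZZ$;
\item $\zeta_D$ uniform on the unit disc, for each dyadic interval $D\subseteq[0,w)$ of length at least $1$;
\item $U$ uniform on the disc of radius $\eps w$ centered at the origin.
\end{itemize}
We define
\begin{gather*}
\theta_j(t)=\sum_{z}\xi_{j,z}\,\psi(2^{-j}t-z),\qquad \theta=\sum_{j=1}^K\theta_j,\qquad h(t)=\frac{\eps}{K+1}\sum_{D\ni t}\zeta_D,\\
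f(t)=U+\int_0^t\e(\theta(u))\,(1+h(u))\,du.
\end{gather*}
Write $\theta_{>m}=\sum_{j>m}\theta_j$. We have $|h|\le\eps$ and $|\theta_j|\le4a_j$. Moreover, $\theta_j$ is $4a_j2^{-j}$-Lipschitz and has a primitive bounded by $4a_j2^j$.

\subsection{Deterministic geometry}

The results of this subsection hold for every value of the random variables.

\begin{lemma}[Flatness]\label{lem:flat}
There is a constant $C_0\ge1$, not depending on $\eps\le1$, with the following property. Let $[t,t']\subseteq[0,w]$ have length $s\ge1$, let $\kappa=\lfloor\log s\rfloor$, and let $u\in[t,t']$. Then both $\int_t^{t'}\e(\theta)$ and $f(t')-f(t)$ are within $C_0\eps s$ of $s\,\e(\theta_{>\kappa}(u))$.
\end{lemma}
\begin{proof}
Let $F_m=\int_t^{t'}\e(\theta_{>m})$, so that $F_{m-1}-F_m=\int_t^{t'}\e(\theta_{>m})(\e(\theta_m)-1)$. We have $|\e(\theta_m)-1-\sqrt{-1}\,\theta_m|\le8a_m^2$. Integrating the linear term by parts gives
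\[
|F_{m-1}-F_m|\le8a_m^2s+4a_m2^m\Big(2+s\sum_{j>m}4a_j2^{-j}\Big).
\]
By Cauchy--Schwarz, $\sum_{m<j}a_ma_j2^{m-j}\le\sum_ja_j^2\le4\eps^2$. Summing over $1\le m\le\kappa$ therefore gives $|F_0-F_\kappa|\le C\eps s$. The function $\theta_{>\kappa}$ varies by at most $s\sum_{j>\kappa}4\eps2^{-j}\le8\eps$ on $[t,t']$, so $|F_\kappa-s\,\e(\theta_{>\kappa}(u))|\le8\eps s$. Finally, $|f(t')-f(t)-F_0|\le\eps s$.
\end{proof}

We now fix $\eps=1/(1000C_0)$. In particular,
\begin{equation}\label{eq:bilip}
0.99\,|t'-t|\le|f(t')-f(t)|\le1.01\,|t'-t|\qquad\text{whenever }|t'-t|\ge1.
\end{equation}
The next lemma says that the curve passes transversally through circles centered on it.

\begin{lemma}[Thin annuli]\label{lem:annulus}
Let $t_0\in[0,w]$ be an integer, $\rho\ge0$, and $\delta\ge\max\{1,\rho/K\}$. At most $C\delta$ integers $t\in[0,w]$ satisfy $\big||f(t)-f(t_0)|-\rho\big|\le\delta$.
\end{lemma}
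\begin{proof}
If $\rho\le10\delta$, then \eqref{eq:bilip} gives $|t-t_0|\le12\delta$. Otherwise, take two such integers $t,t'$ on the same side of $t_0$, with $t$ the nearer one. Put $s_0=|t-t_0|$ and $s=|t'-t|$. It suffices to show that $s\le4\delta$, so assume $s\ge\delta$.

By \eqref{eq:bilip}, $s\le s_0\le2\rho\le2Ks$. Hence $\kappa_0=\lfloor\log s_0\rfloor$ and $\kappa=\lfloor\log s\rfloor$ differ by at most $\log K+2$. Proposition~\ref{prop:amp}(3) then gives $|\theta_{>\kappa}(t)-\theta_{>\kappa_0}(t)|\le8\eps$. Apply Lemma~\ref{lem:flat} with $u=t$ to both intervals. It shows that $f(t)-f(t_0)$ and $f(t')-f(t)$ form an angle of at most $1/10$. Projecting onto the direction of the first vector,
\[
|f(t')-f(t_0)|\ge|f(t)-f(t_0)|+s/2,
\]
and so $s\le4\delta$.
\end{proof}

\subsection{The multi-point estimate}

Let $g$ be the image of one fixed realization of the curve under a fixed isometry. Call an integer $t\in[0,w]$ a \emph{contact} if $|f(t)-g(u)|\le4$ for some integer $u\in[0,w]$. We will bound the probability that given integers $t_0<t_1<\dots<t_q$ are all contacts.

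For $i\in[q]$, the $i$th \emph{gap} is $I_i=[t_{i-1},t_i]$, and $s_i$ is its length. Order the gaps by declaring $i\prec i'$ when $(s_i,i)$ precedes $(s_{i'},i')$ lexicographically. Let $i^-$ and $i^+$ be the nearest indices to the left and to the right of $i$ that are $\succ i$, when these exist. The \emph{parent} of $i$ is the $\prec$-smaller of those of $i^-,i^+$ that exist.

This defines the Cartesian tree of the sequence of gaps \cite{Vui80}. It is a binary tree whose in-order labeling is $1,\dots,q$. The descendants of $i$, including $i$ itself, are the indices strictly between $i^-$ and $i^+$, where a missing index imposes no restriction. Let $p_i$ be the length of the parent gap, with $p_i=w$ at the root. For $1\le s\le p\le w$ define
\[
W(s,p)=\frac1s\left(K2^{-d/3}+\Big(\frac{K}{d+1}\Big)^{3/4}\right),\qquad d=\lfloor\log p\rfloor-\lfloor\log s\rfloor.
\]

\begin{proposition}\label{prop:multi}
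For all $q\ge0$, we have $\displaystyle\Pr[t_0,\dots,t_q\text{ are contacts}]\le\frac Cw\prod_{i=1}^qC\,W(s_i,p_i)$.
\end{proposition}

\begin{proof}
The plan is to give each gap two variables of its own. One rotates the gap almost rigidly while barely moving the larger gaps. The other smooths its increment on a small disc.

\emph{Step 1: Choosing the variables.} Put $\kappa_i=\lfloor\log s_i\rfloor$ and $d_i=\lfloor\log p_i\rfloor-\kappa_i$. Call $i$ \emph{active} if $d_i\ge30$, in which case $p_i\ge2^{29}s_i$. For active $i$, the interval $[\kappa_i+d_i/3,\kappa_i+2d_i/3]$ contains at least $d_i/4$ levels. By Proposition~\ref{prop:amp}(2), it contains a level $j_i$ with $a_{j_i}\ge\eps(d_i/8K)^{3/4}$. Choose $z_i$ so that
\[
\psi_i(t)=\psi(2^{-j_i}t-z_i)\qquad\text{satisfies}\qquad\psi_i(t_i)\ge1/2.
\]
The support of $\psi_i$ lies within distance $4\cdot2^{j_i}<p_i$ of $t_i$. The gaps $i^\pm$ have length at least $p_i$. Therefore
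\begin{equation}\label{eq:support}
\text{the support of $\psi_i$ meets only descendants of $i$ and the gaps $i^-,i^+$.}
\end{equation}
The pairs $(j_i,z_i)$ are distinct. Indeed, if $i\prec i'$ had the same pair, then $i'\in\{i^-,i^+\}$ by \eqref{eq:support}, and so $2^{j_{i'}}>s_{i'}\ge p_i>2^{j_i}$, a contradiction.

Set $\omega_i=\min\{a_{j_i},\eta2^{d_i/3}\}$ for active $i$, and $\omega_i=\eta$ otherwise. In both cases,
\begin{equation}\label{eq:omega}
1/(s_i\omega_i)\le C\,W(s_i,p_i).
\end{equation}
For active $i$, divide $[-a_{j_i},a_{j_i}]$ into equal intervals of length between $\omega_i$ and $2\omega_i$. Write $\xi_{j_i,z_i}=\xi_i^0+\beta_i$, where $\xi_i^0$ is the left endpoint of the interval containing $\xi_{j_i,z_i}$. Then $\beta_i$ is independent of $\xi_i^0$ and uniform on an interval of that length. For every $i$, also choose a dyadic interval $D_i\subseteq I_i$ of length at least $\max\{1,s_i/4\}$.

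Let $\sF$ be generated by the $\xi_i^0$, the remaining $\xi_{j,z}$, and the $\zeta_D$ with $D\notin\{D_1,\dots,D_q\}$. Let $\theta^0,h^0$ be obtained from $\theta,h$ by setting all $\beta_i$ and $\zeta_{D_i}$ to zero. Define
\[
\Delta_i=f(t_i)-f(t_{i-1}),\qquad V_i=\int_{I_i}\e(\theta^0)(1+h^0),\qquad\alpha_i=\sum_{i'}\beta_{i'}\psi_{i'}(t_i).
\]
The last sum is over active ancestors $i'$ of $i$, including $i$ itself if it is active. The vector $V_i$ is $\sF$-measurable. It is a chord of a possible realization of the curve, so $0.99s_i\le|V_i|\le1.01s_i$.

\emph{Step 2: Gaps rotate rigidly.} We claim that
\begin{equation}\label{eq:rigid}
|\Delta_i-\e(\alpha_i)V_i|\le C\eta s_i.
\end{equation}
Replacing $h$ by $h^0$ changes $\Delta_i$ by at most $\eta s_i$. It therefore suffices to show $\int_{I_i}|\theta-\theta^0-\alpha_i|\le C\eta s_i$, where $\theta-\theta^0=\sum_{i'\text{ active}}\beta_{i'}\psi_{i'}$. By \eqref{eq:support}, only two kinds of active $i'$ contribute.

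First, $i'$ may be an ancestor of $i$. For $t\in I_i$ we then have
\[
\beta_{i'}|\psi_{i'}(t)-\psi_{i'}(t_i)|\le2\eta2^{d_{i'}/3}\,2^{-j_{i'}}s_i\le4\eta\,s_i/s_{i'}.
\]
The lengths of the active ancestors are at least $s_i$, and each is at least $2^{29}$ times the previous one. These terms thus sum to at most $8\eta$ at each $t$.

Second, $i$ may equal $(i')^+$ or $(i')^-$. Then
\[
\int\beta_{i'}|\psi_{i'}|\le2\eta2^{d_{i'}/3}\cdot2\cdot2^{j_{i'}}\le4\eta\,p_{i'},\qquad p_{i'}\le s_i.
\]
Suppose $i'<i''$ are active and $(i')^+=(i'')^+=i$. All indices strictly between $i'$ and $i$ are $\prec i'$. Hence $(i'')^-$ exists and is $\preceq i'$, so $p_{i''}\le s_{i'}\le2^{-29}p_{i'}$. The values $p_{i'}$ on this side therefore sum to at most $2s_i$. The other side is symmetric, and \eqref{eq:rigid} follows.

\emph{Step 3: Counting.} The variable $U$ translates the curve and does not affect the $\Delta_i$. For integers $u_0,\dots,u_q\in[0,w]$, write $G_i=g(u_i)-g(u_{i-1})$. A union bound, followed by integration over $U$, gives
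\begin{equation}\label{eq:union}
\Pr[t_0,\dots,t_q\text{ are contacts}]\le\frac{C}{w^2}\sum_{u_0,\dots,u_q}\Pr\big[|\Delta_i-G_i|\le8\text{ for all }i\in[q]\big].
\end{equation}
Fix $u_0$ and condition on $\sF$. Put $\delta_i=C_2(\eta s_i+1)$ for a large absolute constant $C_2$. By \eqref{eq:rigid}, the event in \eqref{eq:union} implies
\begin{equation}\label{eq:star}
|\e(\alpha_i)V_i-G_i|\le\delta_i\qquad\text{for all }i.
\end{equation}
We make three observations.
\begin{enumerate}
\item[(a)] Condition \eqref{eq:star} forces $\big||G_i|-|V_i|\big|\le\delta_i$. Choose $u_1,u_2,\dots$ in turn and apply Lemma~\ref{lem:annulus} to $g$. This leaves at most $\prod_iC\delta_i$ sequences $(u_1,\dots,u_q)$.
\item[(b)] For each such sequence, \eqref{eq:star} confines $\alpha_i$ to an arc of length at most $C\delta_i/s_i$. Reveal the $\beta_i$ in decreasing $\prec$-order. For active $i$, the angle $\alpha_i$ equals $\beta_i\psi_i(t_i)$ plus a quantity already revealed. Here $\psi_i(t_i)\ge1/2$, and $\beta_i$ is uniform on an interval of length between $\omega_i$ and $1$. Hence \eqref{eq:star} has probability at most $\prod_{i\text{ active}}C\delta_i/(s_i\omega_i)$.
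\item[(c)] Condition also on all the $\beta_i$, which determines whether \eqref{eq:star} holds. Then $\Delta_i$ is a constant plus $\frac{\eps}{K+1}\zeta_{D_i}\int_{D_i}\e(\theta)$. By Lemma~\ref{lem:flat}, the $\Delta_i$ are therefore independent and uniform on discs of radius at least $c\eta s_i$. The event $|\Delta_i-G_i|\le8$ has probability at most $\min\{1,C(\eta s_i)^{-2}\}\le C/\delta_i^2$.
\end{enumerate}
Multiplying these bounds, an active gap contributes at most $C/(s_i\omega_i)$. An inactive gap contributes at most $C/\delta_i\le C/(s_i\omega_i)$. Summing over the $w+1$ values of $u_0$ and using \eqref{eq:omega} finishes the proof.
\end{proof}

\subsection{Intersection tails: Proof of Theorem~\ref{thm:curve}}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
For the first property, let $t\ge1$ and $\kappa=\lfloor\log t\rfloor$. We have $t\,|\theta_{>\kappa}(0)|\le2^{\kappa+1}\cdot4\eps(K-\kappa)\le4\eps w$. Lemma~\ref{lem:flat} on $[0,t]$ with $u=0$ then gives $|f(t)-t|\le(C_0+5)\eps w\le w/100$. For $t<1$ the bound is immediate.

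For the second property, condition on the second curve. After an isometry, we may call it $g$ and call the first curve $f$. Let $X$ be the number of contacts. Every site of a trace is within distance $2$ of the position of the curve at some integer time, and a disc of radius $2$ contains at most $25$ sites. Hence $|\Sigma\cap\Sigma'|\le25X$.

The sum of $1/s$ over the integers with a given value of $\lfloor\log s\rfloor$ is at most $1$. So, for every $p\le w$,
\begin{equation}\label{eq:green}
\sum_{s=1}^pW(s,p)\le\sum_{d=0}^K\left(K2^{-d/3}+\Big(\frac K{d+1}\Big)^{3/4}\right)\le CK.
\end{equation}
We now sum Proposition~\ref{prop:multi} over $t_0$ and over $(s_1,\dots,s_q)$, with $q=r-1$. There are at most $4^q$ binary trees on $q$ nodes. For each of them, keep only the constraints $s_i\le p_i$, and sum over the $s_i$ from the leaves to the root using \eqref{eq:green}. This gives
\begin{equation}\label{eq:degrees}
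\EE\binom Xr\le C(CK)^{r-1}\qquad\text{for every }r\ge1.
\end{equation}
Finally, let $x=e^{25\lambda}-1$. For $\lambda\le c_1/K$ with $c_1$ small,
\[
\EE\,e^{25\lambda X}=\sum_{r\ge0}x^r\,\EE\binom Xr\le1+Cx\sum_{r\ge1}(CKx)^{r-1}\le1+C_1\lambda.\qedhere
\]
\end{proof}

\section{Lower bounds}

\subsection{Coordinate decomposition of the likelihood ratio}

The next lemma is the case of two-valued signals in \cite[Theorem 4.4]{Kun24}, with no truncation of the degree. We include the short proof.

\begin{lemma}\label{lem:coord}
Let $S,S'$ be independent draws from a prior on $\mathcal S$, and suppose that $R=\chi^2(\sP_1\,\|\,\sP_0)$ is finite. The likelihood ratio $L$ of the mixture $\EE_S\PP_S$ to $\QQ$ satisfies
\[
\EE_\QQ L^2=\sum_{T\subseteq[n]^2}R^{|T|}\Pr[T\subseteq S]^2=\EE\exp\big(D_+|S\cap S'|\big),
\]
and $\Risk(\mathcal S)\ge1-\frac12(\EE_\QQ L^2-1)^{1/2}$.
\end{lemma}
\begin{proof}
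With $L_1=d\sP_1/d\sP_0$, we have
\[
L=\EE_S\prod_{v\in S}L_1(y_v)=\sum_T\Pr[T\subseteq S]\prod_{v\in T}(L_1(y_v)-1).
\]
The products on the right are orthogonal under $\QQ$ and have squared norms $R^{|T|}$. This gives the first equality. The second follows from $\sum_{T\subseteq S\cap S'}R^{|T|}=(1+R)^{|S\cap S'|}$. The risk is at least $1-\frac12\EE_\QQ|L-1|$, and Cauchy--Schwarz completes the proof.
\end{proof}

\subsection{Chains of curves}

Fix a power of two $w\ge w_0$. A \emph{route} is a nearest-neighbor walk $v_1,\dots,v_M$ in the lattice $(w/4)\ZZ^2$ such that $\|v_i-v_j\|_\infty\le3w$ implies $|i-j|\le24$. A straight row is a route. So is any initial segment of a snake whose rows have length at least $4w$, are spaced $4w$ apart, and are joined alternately at their right and left ends.

\begin{lemma}\label{lem:chain}
For every route with $M\ge100$ nodes, there is a random set $\Sigma\subseteq\ZZ^2$ with the following properties.
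\begin{enumerate}
\item $\Sigma$ lies within $\ell^\infty$ distance $0.6w$ of the nodes of the route.
\item $\Sigma$ always contains a self-avoiding path with at least $Mw/50$ sites.
\item If $\Sigma'$ is an independent copy and $0\le\lambda\le c/\log w$, then $\EE\exp(\lambda|\Sigma\cap\Sigma'|)\le\exp(C\lambda M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
At each node $v_i$, place a \emph{cross} made of the two curves $v_i+(f-w/2)$ and $v_i+\sqrt{-1}\,(\tilde f-w/2)$. Here all $2M$ curves $f,\tilde f$ are independent copies of the curve in Theorem~\ref{thm:curve}. Let $\Sigma$ be the union of their traces. The first claim follows from Theorem~\ref{thm:curve}(1).

Consider a horizontal and a vertical curve based at equal or adjacent nodes. They cross a common square from left to right and from bottom to top, respectively, so they intersect. Hence $\Sigma$ is connected.

Take a shortest path in $\Sigma$ from the first cross to the last, and let $P$ be its number of steps. Two sites at most $w$ steps apart belong to crosses whose nodes are within distance $2.2w$. The indices of these crosses differ by at most $24$. Thus $M-1\le24(P/w+1)$, which gives $P\ge Mw/50$.

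Finally, $|\Sigma\cap\Sigma'|$ is at most the sum of the overlaps of all pairs of traces, one from each copy. The pairs that can overlap form a bipartite graph of maximum degree at most $98$. Its edges split into $98$ matchings, each with at most $2M$ edges. Within a matching the overlaps are independent. H\"older's inequality and Theorem~\ref{thm:curve}(2) bound the exponential moment by $(1+98C_1\lambda)^{2M}$, provided $98\lambda\le c_1/\log w$.
\end{proof}

\subsection{All cluster sizes: Proof of Theorem~\ref{thm:lower}}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $\lambda=D_+$. By Lemma~\ref{lem:coord}, it suffices to find a random $S\in\Path_k$ with $\EE\exp(\lambda|S\cap S'|)\to1$. Passing to a subset only decreases overlaps. It is thus enough to find a random subset of $[n]^2$ that always contains a member of $\Path_k$ and has this property.

\emph{Case 1: $k\ge\sqrt n$.} Here $\tau\le C/\log n$, so $\lambda\le Cc_*/\log n$. Let $w$ be the largest power of two not exceeding $\min\{n/20,\,n^2/(200k)\}$.

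If there is no such $w\ge w_0$, then $k\ge cn^2$. A fixed path then gives $e^{\lambda k}\to1$, since $\lambda k\le C\lambda k^2/n^2\to0$.

Otherwise, a snake with $M=\lfloor n^2/(2w^2)\rfloor\ge200$ nodes fits in $[w,n-w]^2$. We have $Mw/50\ge n^2/(200w)\ge k$ and $M\le C(1+k^2/n^2)$. For $c_*$ small, Lemma~\ref{lem:chain} bounds the exponential moment by $\exp(C\lambda(1+k^2/n^2))\to1$.

\emph{Case 2: $k<\sqrt n$.} Let $m=k/\log n$. We first find a random set $\Sigma$ that lies in a square of side $O(\sqrt n)$, contains a path with $k$ sites, and satisfies
\begin{equation}\label{eq:sqrt}
\EE\exp(\lambda|\Sigma\cap\Sigma'|)\le\sqrt n.
\end{equation}
If $m\le w_0$, take a straight path with $k$ sites. Then $\lambda k\le c_*(1+w_0)\log n$, which gives \eqref{eq:sqrt} for $c_*$ small.

If $m>w_0$, let $w$ be the smallest power of two that is at least $m$. Apply Lemma~\ref{lem:chain} to a row of $M=\lceil50\log n\rceil$ nodes, so that $k\le Mw/50\le Ck$. Since $\tau\le C/\log w$, the lemma applies for $c_*$ small. It gives the bound $\exp(Cc_*\log n)$, and \eqref{eq:sqrt} follows.

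The grid contains at least $cn$ disjoint squares of the required size. Place $\Sigma$ in one of them chosen uniformly at random. The exponential moment of the resulting set is at most $1+\sqrt n/(cn)\to1$.
\end{proof}

\section{Upper bounds}

\subsection{The score}

We first reduce the noise model to a single number.

\begin{lemma}\label{lem:score}
Suppose $D_->0$. There are a function $\varphi$ and a number $\bar\mu$ with $\bar\mu^2\ge\min\{D_-,1\}/3$ such that
\[
\EE_{\sP_0}\varphi=0,\qquad\EE_{\sP_1}\varphi=\bar\mu>0,\qquad\Var_{\sP_0}\varphi\le1,\qquad\Var_{\sP_1}\varphi\le1,\qquad|\varphi|\le1/\bar\mu.
\]
\end{lemma}
\begin{proof}
Let $p_0,p_1$ be densities. Put $r=(p_1-p_0)/(p_1+p_0)$ and $\Delta=\int(p_1-p_0)^2/(p_1+p_0)$. Then
\[
\EE_{\sP_1}r-\EE_{\sP_0}r=\EE_{\sP_1}r^2+\EE_{\sP_0}r^2=\Delta,\qquad\Delta\ge\int(\sqrt{p_1}-\sqrt{p_0})^2=2(1-e^{-D_-/2}).
\]
Take $\varphi=(r-\EE_{\sP_0}r)/\sqrt{2\Delta}$ and $\bar\mu=\sqrt{\Delta/2}$.
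\end{proof}

We set $\varphi(y_v)=0$ for sites $v$ outside the grid.

\subsection{A local test of low coordinate degree}

\begin{proposition}\label{prop:local}
Let $K$ be sufficiently large, let $\bar\mu^2\ge2^{18}/K$, and let $Q\subseteq\ZZ^2$ be a square of side $2^K$. Put $\ell=2^{K-2}$. There is a test, using only the observations in $Q$ and computable in time $2^{O(K)}$, with the following properties.
\begin{enumerate}
\item Under $\QQ$, it fires with probability at most $65/K$.
\item Under $\PP_S$, it fires with probability at least $1-65/K$ whenever $S\cap Q$ contains a self-avoiding path with $\ell$ sites.
\end{enumerate}
\end{proposition}

For $0\le j\le K$, a \emph{$j$-box} is a square of side $2^j$ in the dyadic subdivision of $Q$. Call $S$ \emph{sparse} if $\bar\mu\,|S\cap A|\le2K^2\cdot2^j$ for every $j$ and every $j$-box $A$. Subsets of sparse sets are sparse. Sets that are not sparse will be found by a linear scan. For sparse sets we amplify the signal by repeated squaring, as in \cite{CZ18}.

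\begin{definition}
A \emph{$(J,B,b)$-family} assigns to each $J$-box $x$ a statistic $Y_x$. Each $Y_x$ is a multilinear polynomial in $(\varphi(y_v))_{v\in x}$ with non-negative coefficients and no constant term. Write $m_x=\EE_{\PP_S}Y_x$ and $m(A)=\sum_{x\subseteq A}m_x$. We require, for every sparse $S$:
\begin{enumerate}
\item[(F1)] $\Var_{\PP_S}Y_x\le1$ for all $x$;
\item[(F2)] $m(A)\le B2^{j-J}$ for every $j\ge J$ and every $j$-box $A$;
\item[(F3)] $m(Q)\ge b\,\ell\,2^{-J}$ if $S$ is a self-avoiding path in $Q$ with $\ell$ sites.
\end{enumerate}
\end{definition}

\noindent The $Y_x$ are independent. The means $m_x$ are non-negative and increasing in $S$, and $m_x=0$ if $S$ misses $x$.

\begin{lemma}[Amplification]\label{lem:amplify}
Let $G,N\ge1$ be integers with $J'=J+2G+N-1\le K-2$. Suppose that $B^2\le2^{G-1}$ and $B/b\le2^{G-3}$. From a $(J,B,b)$-family one can form a $(J',\sqrt NB^2/8,\sqrt Nb^2/64)$-family of at most twice the degree.
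\end{lemma}
\begin{proof}
Put $E=J+G+N-1$ and fix an $E$-box $H$. For each of the $N$ values $j\in\{J+G,\dots,E\}$, define a matrix $M_j$ indexed by the $J$-boxes in $H$. Its $(x,x')$ entry is $2^{2J-E-j}$ if $x\ne x'$ lie in a common $j$-box, and zero otherwise. With $Y=(Y_x)_{x\subseteq H}$ and $m=(m_x)_{x\subseteq H}$, set
\[
M=\frac{1}{4\sqrt N}\sum_jM_j,\qquad Z_H=Y^\top MY.
\]
For each $J'$-box $H'$, the new statistic is $Y'_{H'}=2^{-G-1}\sum_{H\subseteq H'}Z_H$. It is multilinear with non-negative coefficients, since $M$ has zero diagonal.

\emph{Upper bound on the means.} Summing over the $j$-boxes $A\subseteq H$, we have
\begin{equation}\label{eq:mean}
m^\top M_jm=2^{2J-E-j}\Big(\sum_Am(A)^2-\sum_xm_x^2\Big).
\end{equation}
By (F2), $\sum_Am(A)^2\le B2^{j-J}m(H)$. Hence $\EE Z_H\le\frac14\sqrt N\,B2^{J-E}m(H)$. Summing over the $H$ in a larger box and using (F2) again gives (F2) for the new family.

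\emph{Variances.} Counting entries gives $\langle M_j,M_{j'}\rangle\le2^{-|j-j'|}$, so $\|M\|_F^2\le3/16$. Also,
\[
\|M_jm\|^2\le4^{J-E}\sum_Am(A)^2\le2^{j-E}\,B2^{J-E}m(H).
\]
The triangle inequality then gives $\|Mm\|^2\le B2^{J-E}m(H)$. The Efron--Stein decomposition of $Z_H$ under $\PP_S$ is
\[
Z_H=m^\top Mm+2(Mm)^\top(Y-m)+(Y-m)^\top M(Y-m).
\]
By orthogonality and (F1),
\[
\Var Z_H\le4\|Mm\|^2+2\|M\|_F^2\le1+4B2^{J-E}m(H).
\]
There are $4^G$ boxes $H$ in $H'$, and their statistics are independent. Using (F2),
\[
\Var Y'_{H'}\le4^{-G-1}\big(4^G+4B^22^G\big)\le1.
\]

\emph{Lower bound on the means.} Let $S$ be a sparse path with $\ell$ sites, and put $T=m(Q)\ge b\ell2^{-J}$. Any $2^j$ consecutive sites of the path meet at most four $j$-boxes, so $S$ meets at most $4\ell2^{-j}$ of them. Summing now over all of $Q$, Cauchy--Schwarz and (F2) give
\[
\sum_Am(A)^2\ge\frac{2^jT^2}{4\ell},\qquad\sum_xm_x^2\le BT\le\frac{B2^JT^2}{b\ell}\le\frac{2^jT^2}{8\ell}.
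\]
By \eqref{eq:mean}, $\sum_H\EE Z_H\ge\frac{\sqrt N}{32}\,b^2\ell2^{-E}$. Multiplying by $2^{-G-1}$ gives (F3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
The variables $\varphi(y_v)$ form a $(0,B_0,b_0)$-family with $B_0=2K^2$ and $b_0=\bar\mu$. We apply Lemma~\ref{lem:amplify} for $r=\lceil\log\log K\rceil$ rounds. We use $G=\lceil\sqrt K\rceil$ throughout, and $N_i=\lceil2^{-i-2}K\rceil$ in round $i$. Let $B_i,b_i$ be the resulting parameters.

Since $KB_i\le(KB_{i-1})^2$, we have $B_i\le(2K^3)^{2^r}=\exp(O(\log^2K))$. The numbers $\tilde b_i=\sqrt K\,b_i$ satisfy $\tilde b_0\ge2^9$ and $\tilde b_i\ge2^{-i/2-7}\tilde b_{i-1}^2$. Therefore
\[
\log\tilde b_i\ge2^i\Big(9-\sum_{i'\ge1}(i'/2+7)2^{-i'}\Big)=2^i.
\]
The final level $J$ is at most $K/4+2Gr\le K-2$. So, for large $K$, the hypotheses of the lemma hold in every round, and $b_r\ge\sqrt K$.

Let $Z=2^{J-K}\sum_xY_x$, summed over the final family. Its coordinate degree is at most $2\log K$. The test fires if
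\[
Z\ge\sqrt K/8,\qquad\text{or}\qquad2^{-j}\sum_{v\in A}\varphi(y_v)\ge K^2\ \text{ for some $j$ and some $j$-box }A.
\]
Under $\QQ$, the statistic $Z$ is centered with variance at most $1$, so the first event has probability at most $64/K$. Each normalized box sum has variance at most $1$ and summands bounded by $\sqrt K$. By Bernstein's inequality, the second event has probability at most $2\cdot4^K\exp(-K^{3/2})\le1/K$.

Now suppose that $S\cap Q$ contains a path with $\ell$ sites. If $S$ is not sparse, then some normalized box sum has mean at least $2K^2$ and variance at most $1$. If $S$ is sparse, then $\Var Z\le1$. Monotonicity of the means and (F3), applied to the path, then give $\EE Z\ge b_r/4\ge\sqrt K/4$. In either case Chebyshev's inequality finishes the proof.
\end{proof}

\subsection{From local to global: Proof of Theorem~\ref{thm:upper}}

We use that at most $16^N$ connected subsets of $\ZZ^2$ of size $N$ contain a given site. This follows by encoding a traversal of a spanning tree, which also lists them efficiently.

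\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $m=k/\log n$, and let $m_0$ be a large absolute constant. We choose $C_*$ large in terms of $m_0$.

\emph{Case 1: $D_-\ge C_*\tau$ and $m\le m_0$.} Here $kD_-\ge C'(k+\log n)$, where $C'$ is as large as we like. Reject the null if some connected set of $k$ sites has likelihood ratio at least $1$. For one fixed set, Markov's inequality applied to the square root of the likelihood ratio, or of its reciprocal, bounds each error probability by $e^{-kD_-/2}$. Every member of $\Conn_k$ contains a connected set of exactly $k$ sites. The risk is therefore at most $(n^216^k+1)e^{-kD_-/2}\to0$. There are $n^{O(1)}$ sets to examine.

\emph{Case 2: $D_-\ge C_*\tau$ and $m>m_0$.} Let $\ell$ be the largest power of two with $\ell^2\le m$, and put $K=\log\ell+2$. Then $\tau\ge1/(2K)$. For $m_0$ and $C_*$ large, Lemma~\ref{lem:score} gives $\bar\mu^2\ge2^{18}/K$, and we also have $65/K\le2^{-256}$.

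Tile the grid by $\ell\times\ell$ \emph{cells}. For each cell, run the test of Proposition~\ref{prop:local} on a square of side $4\ell$ containing the cell and its eight neighbors. Position these squares in the same way for all cells. Cells that are congruent modulo $4$ in both coordinates then have independent tests. With $N=\lceil\log n\rceil$, reject the null if there is a connected set of $N$ cells at least half of which fire.

Any $N/2$ cells include at least $N/32$ in a single congruence class. So, for a fixed set of $N$ cells whose tests each err with probability at most $2^{-256}$, the probability that at least half of them err is at most $2^N2^{-8N}$. There are at most $n^216^N\le2^{6N}$ connected sets of $N$ cells. Under $\QQ$, the test therefore rejects with probability at most $2^{-N}$.

Now let $S\in\Conn_k$. The cells met by $S$ form a connected set, and there are at least $k/\ell^2\ge\log n$ of them. Fix a connected subset of $N$ of these cells. Since $k>9\ell^2$, the set $S$ leaves the $3\times3$ block of cells around each one. It thus contains a self-avoiding path with $\ell$ sites inside that block. Proposition~\ref{prop:local} applies to all $N$ cells, and the test fails to reject with probability at most $2^{-7N}$. The running time is again $n^{O(1)}$.

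\emph{Case 3: $D_-<C_*\tau$ and $D_-k^2/n^2\to\infty$.} Then $\tau k^2/n^2\to\infty$. Since $\tau k^2\le k\log n+k^2$, this forces $k\ge n$ for large $n$. Hence $\tau\to0$, $D_-<1$, and $\bar\mu^2\ge D_-/3$. The statistic $\sum_v\varphi(y_v)$ has variance at most $n^2$ under every hypothesis. Its mean is $0$ under $\QQ$ and at least $\bar\mu k$ under $\PP_S$. Thresholding it at $\bar\mu k/2$ gives risk at most $8n^2/(\bar\mu k)^2\to0$.
\end{proof}

\section{Applications}

\subsection{Gaussian models: Proof of Corollaries~\ref{cor:gauss} and~\ref{cor:cross}}

\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
We have $\Risk(\Path_k)\le\Risk(\Conn_k)$, $D_+=\mu^2$, and $D_-=\mu^2/4$. Apply Theorems~\ref{thm:lower} and~\ref{thm:upper}, separately along the subsequences on which each term attains the minimum defining $\mu_*$. For the last claim, note that $\tau k^2/n^2\to0$ when $k=o(n\sqrt{\log n})$.
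\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cross}]
A crossing belongs to $\Conn_n$ and $\tau(n,n)\asymp1/\log n$, so Theorem~\ref{thm:upper} gives the upper bound. For the lower bound, take a power of two $w\in[2n,4n)$. Translate the curve of Theorem~\ref{thm:curve} so that the point $w/2$ moves to the center of the grid. The curve starts to the left of the grid, ends to its right, and stays within $n/25$ of the middle row. Its trace therefore contains a self-avoiding crossing of $[n]^2$. For $\mu^2\le c/\log n$, the resulting prior has $\EE\exp(\mu^2|S\cap S'|)\le1+C_1\mu^2\to1$. Lemma~\ref{lem:coord} completes the proof.
\end{proof}

\subsection{Channel universality: Proof of Corollary~\ref{cor:univ}}

\begin{proof}[Proof of Corollary~\ref{cor:univ}]
Write $L_x=d\mathcal Q_x/d\mathcal Q_0$. As $x\to0$, the functions $((L_x-1)/x)^2$ converge to $\sigma^2$ in $L^1(\mathcal Q_0)$. Hence $D_+\sim Fx^2$. The functions $(1+\sqrt{L_x})^{-2}$ are bounded by $1$ and tend to $1/4$ in probability. Therefore
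\[
2(1-e^{-D_-/2})=\EE_{\mathcal Q_0}\frac{(L_x-1)^2}{(1+\sqrt{L_x})^2}\sim\frac{Fx^2}4,
\]
and so $D_-\sim Fx^2/4$. The two preceding proofs use the noise model only through $D_+$ and $D_-$, so they apply with $Fx_n^2$ in place of $\mu^2$.
\end{proof}

\end{document}
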